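# The Tits alternative for analytic area-preserving diffeomorphisms of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group of real-analytic area-preserving diffeomorphisms of a compact oriented surface either contains a non-abelian free group or is virtually solvable. This proves a conjecture of Franks and Handel. We also solve the Burnside problem for $C^2$ area-preserving diffeomorphisms of the sphere, with no bound on the exponent.

## 1. Introduction

Let $M$ be a compact connected oriented analytic surface, possibly with boundary, and let $\mu$ be a smooth area form of total area $1$. Write $\mathrm{Diff}^r_\mu(M)$ for the $C^r$ diffeomorphisms preserving $\mu$, and $F_2$ for the free group of rank two.

Franks and Handel conjectured that every finitely generated group of isotopically trivial elements of $\mathrm{Diff}^\omega_\mu(M)$ contains $F_2$ or is virtually solvable [FH, Conjecture 1.11]. To my knowledge, the best previous results are the following.

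- Franks and Handel proved the conjecture in genus $0$ for groups containing an element of infinite order with zero entropy and at least three periodic points [FH, Theorem 1.12].
- Hurtado and Xue found free subgroups in groups of torus diffeomorphisms containing an Anosov map, under a transversality assumption [HX].
- For torsion groups the conjecture is a Burnside problem. Guelman and Liousse settled it in positive genus [GL]. On $S^2$, Hurtado, Kocsard and Rodríguez Hertz proved that finitely generated subgroups of $\mathrm{Diff}^\infty_\mu(S^2)$ of *bounded exponent* are finite [HKR].
- Lee and Miller recently proved that smooth area-preserving actions of groups with property (T) on closed surfaces have finite image [LM].

Let $\bar M$ be $M$ with each boundary circle collapsed to a point, and let $\bar g$ be the map induced by $g$. Let $\mathrm{Ham}^r(M)$ consist of the isotopically trivial $g\in \mathrm{Diff}^r_\mu(M)$ such that $\bar g$ is the endpoint of an identity isotopy with zero mean rotation vector. Equivalently, every loop sweeps out zero signed area under this isotopy. For closed $M$ this is the usual Hamiltonian group. In genus $0$ it contains every isotopically trivial element.

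**Theorem A.** *Let $G$ be any subgroup of $\mathrm{Diff}^\omega_\mu(M)$ that does not contain $F_2$. Then $G$ is virtually solvable. If $G\subset \mathrm{Ham}^\omega(M)$, then $G$ is virtually abelian.*

This proves the conjecture, without assuming finite generation or isotopic triviality. Affine groups of the torus show that "solvable" cannot be replaced by "abelian" in the first assertion.

The two main new ingredients do not need analyticity. The first is an analogue for the sphere of Hölder's theorem on free actions on the circle.

**Theorem B.** *Let $G\subset \mathrm{Diff}^2_\mu(S^2)$ be a group in which every non-trivial element has at most two fixed points. Then there is an injective homomorphism $G\to SO(3)$ that preserves rotation angles.*

A non-trivial element of finite order has two fixed points, and finitely generated linear torsion groups are finite by Schur's theorem. This gives:

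**Corollary C.** *Every finitely generated torsion subgroup of $\mathrm{Diff}^2_\mu(S^2)$ is finite.*

The second ingredient handles positive entropy.

**Theorem D.** *Let $G\subset \mathrm{Ham}^2(M)$ be a group not containing $F_2$. Let $p$ be a saddle fixed point of some $f\in G$, with positive eigenvalues, each of whose four branches contains a transverse homoclinic point. Then a finite index subgroup of $G$ preserves $W^u(p)$ or $W^s(p)$.*

Every element of positive entropy has an iterate with such a point: take a non-boundary periodic point of a Katok horseshoe [Ka].

Sections 2 and 3 prove Theorems B and D. Sections 4 and 5 extend the zero entropy argument of [FH] to every genus, using theorems of Le Calvez and Tal. Section 6 proves Theorem A.

We use three standard facts throughout.

**(An)** The fixed set of a non-trivial analytic diffeomorphism of $M$ is nowhere dense and has finitely many components [FH, Proposition 1.2].

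**(Ind)** An isolated fixed point of an orientation- and area-preserving surface homeomorphism has index at most $1$ [PS].

**(PB)** Consider a homeomorphism of the open annulus that is isotopic to the identity and has no wandering points. Let $F$ be a lift and $T$ the deck generator. A lifted open disc $U$ with $F(U)\cap U=\emptyset$ is *positively* (*negatively*) *returning* if $F^n(U)$ meets $T^k(U)$ for some $n>0$ and $k>0$ ($k<0$). If both kinds of disc exist, then $F$ has a fixed point [Fr1]. In particular, every rational between the rotation numbers of two periodic points is the rotation number of a periodic point.

## 2. Proof of Theorem B

By (Ind) and the Lefschetz formula, each $g\ne1$ in $G$ has exactly two fixed points, both of index $1$. Applying this to $g^2$ shows that neither is hyperbolic. On the complementary annulus, all recurrent points have the same rotation number $\theta(g)\in\mathbb R/\mathbb Z$, and $n\theta(g)=0$ only if $g^n=1$ [FH, Proposition 5.3]. This is the rotation angle of $g$; it is defined up to sign.

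Let $\Gamma\subset G$ be finitely generated. Conjugating to almost conformal maps is an idea of [HKR], where it is used for groups of subexponential growth.

**Lemma 2.1.** *There are diffeomorphisms $\varphi_n$ from $S^2$ to the Riemann sphere such that, for each $g\in\Gamma$, the quasiconformal dilatation of $g_n=\varphi_ng\varphi_n^{-1}$ tends to $1$. They can be chosen so that $\nu_n=(\varphi_n)_*\mu$ has centre of mass $0\in\mathbb R^3$.*

*Proof.* A finitely generated subgroup of $\mathrm{Diff}^2_\mu(S^2)$ with no hyperbolic fixed points has subexponential growth of derivatives: $\log\|Dg\|_\infty=o(|g|)$, where $|g|$ is word length [HKR, §3]. So for $\varepsilon>0$,
$$\|v\|_\varepsilon=\sup_{g\in\Gamma}e^{-\varepsilon|g|}\,|Dg\,v|$$
is a maximum over a fixed finite set. It is a continuous Finsler norm for which the generators are $e^\varepsilon$-bi-Lipschitz.

Define a quadratic form on $T_x^*S^2$ by averaging $\xi(v)^2$ over the unit ball of $\|\cdot\|_\varepsilon$. This is the Binet–Legendre construction [MT]. It commutes with linear isomorphisms, and changing the norm by a factor at most $e^\varepsilon$ changes the form by a factor at most $e^{6\varepsilon}$. We obtain a continuous Riemannian metric for which the generators are $e^{3\varepsilon}$-bi-Lipschitz.

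Approximate it by a smooth metric, uniformize, and let $\varepsilon\to0$. Composing with a Möbius map moves the centre of mass to $0$ [He]. ∎

**Lemma 2.2.** *Let $g\neq1$, and let $M_n$ be Möbius maps sending the fixed points of $g_n$ to $0$ and $\infty$, in a fixed order. Then $M_ng_nM_n^{-1}$ converges uniformly to the rotation by $\theta(g)$.*

*Proof.* Each of these maps preserves a finite measure of full support, so the unit circle meets its image. By compactness of normalized quasiconformal maps, the sequence is precompact, and each limit is a rotation.

Pass to a subsequence whose lifts $F_n$ to the universal cover of $\mathbb C^*$ converge to the translation by $\beta$. Recurrent points have rotation number $\theta_n\in\theta(g)+\mathbb Z$ for $F_n$. Suppose $\beta\notin\theta(g)+\mathbb Z$. After passing to a further subsequence, there is a rational $p/q$ with $g^q\ne1$ lying strictly between $\beta$ and all the $\theta_n$, say $\beta<p/q<\theta_n$.

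The maps $F_n^qT^{-p}$ converge to a negative translation, so for large $n$ they have negatively returning discs. A small disc around a recurrent point is positively returning. By (PB), $g^q$ has a third fixed point, a contradiction. ∎

Since $\nu_n$ has centre of mass $0$, there is $r>0$ such that every spherical disc of radius $r$ has $\nu_n$-measure at most $3/5$.

Suppose the two fixed points of $g_n$ approach each other along a subsequence. Let $E_n$ be the complement of the $r$-disc around one of them. After a rotation the fixed points are $0$ and $b_n\to0$, and $M_n(z)=z/(z-b_n)$ shrinks $E_n$ to the point $1$. By Lemma 2.2, $g_nE_n\cap E_n=\emptyset$ for large $n$. If moreover $g^2\neq1$, then $E_n$, $g_nE_n$, $g_n^2E_n$ are pairwise disjoint. This is impossible, since each has measure at least $2/5$.

So if $g^2\ne1$, the fixed points stay apart and $M_n$ can be taken in a compact set. A subsequence of $g_n$ then converges to an elliptic Möbius map of angle $\theta(g)$.

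Let $\Gamma'$ be generated by the elements with $g^2\ne1$. A diagonal subsequence gives a homomorphism $\rho:\Gamma'\to PSL_2(\mathbb C)$, $\rho(g)=\lim g_n$. An involution of $\Gamma'$ has non-trivial image: use Lemma 2.2 if its fixed points stay apart, and $g_nE_n\cap E_n=\emptyset$ otherwise. Thus $\rho(g)$ is elliptic of angle $\theta(g)$ for every $g\neq1$. A purely elliptic Möbius group is conjugate into $SO(3)$ [Be, Theorem 4.3.7].

Suppose $\Gamma'\ne\Gamma$. All elements outside $\Gamma'$ are involutions, so each acts on $\Gamma'$ by inversion, and $\Gamma'$ is abelian. There are two cases.

- If $\Gamma'$ is trivial, then $\Gamma$ is a finitely generated group of exponent $2$. It is finite, and so conjugate into $SO(3)$.
- Otherwise $\Gamma'$ contains an element of order greater than $2$. The product of two elements outside $\Gamma'$ commutes with it, so lies in $\Gamma'$. Hence $\Gamma'$ has index $2$, and $\rho(\Gamma')$ consists of rotations about one axis. Extend $\rho$ by a half-turn about a perpendicular axis.

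Every finitely generated subgroup therefore has an angle-preserving homomorphism to $SO(3)$. By compactness of $SO(3)^G$, so does $G$. Such a homomorphism is injective. ∎

## 3. Positive entropy

Let $G,f,p$ be as in Theorem D. Regard $W^u=W^u(p)$ and $W^s=W^s(p)$ as injectively immersed lines. An *arc* of one of them is the image of a compact interval. The inclination lemma gives:

**(λ)** Every arc of $W^u$ is a $C^1$ limit, from either side, of arcs in either branch of $W^u$. The same holds for $W^s$.

### 3.1. Boxes

A *box* is a $C^1$ embedded square whose horizontal sides are arcs of $W^u$ and whose vertical sides are arcs of $W^s$. By (λ), an arc whose endpoints are transverse homoclinic points has arbitrarily small neighbourhoods that are boxes. The sides of a translate $gQ$ of a box $Q$ keep their labels.

A *horizontal crossing* of $Q$ is a path in $Q$ joining its vertical sides. *Vertical crossings* are defined similarly. A horizontal and a vertical crossing always meet. A set *crosses $Q$ horizontally* (*vertically*) if it contains such a path.

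A *passage of $Q$ through $Q'$* is a box in $Q\cap Q'$ whose horizontal sides lie in the two horizontal sides of $Q$, and whose vertical sides lie in the two vertical sides of $Q'$. Given a passage:

- every horizontal crossing of $Q$ contains a horizontal crossing of the passage, hence of $Q'$;
- every vertical crossing of $Q'$ contains a vertical crossing of the passage, hence of $Q$.

**Lemma 3.1.** *For boxes $Q,Q'$ and $r\ge1$, the box $f^nQ$ has $r$ disjoint passages through $Q'$ for all large $n$.*

*Proof.* The horizontal sides of $Q$ are transverse to $W^s$ at the ends of its left side. Let $b$ be an initial arc of the appropriate branch of $W^u$. By the inclination lemma, for large $n$ the map $f^n$ takes a neighbourhood in $Q$ of the left side to a thin strip whose long sides are $C^1$ close to $b$. By (λ), we can choose $b$ to run through $Q'$ at least $r$ times, parallel to a horizontal side. ∎

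Two translates of $W^u$ *cross* if they have a common point at which their germs differ. Translates that meet without crossing are equal as immersed lines. Indeed, a maximal common piece could end only if a branch converged to a point, and (λ) excludes this.

**Lemma 3.2.** *Suppose $hW^u$ crosses $W^u$, and let $E$ be a box. For all large $n$, every horizontal crossing of $hf^nE$ contains two disjoint vertical crossings of $f^nE$.*

*Proof.* Take a box around an arc of $W^u$ that contains the crossing point. In its interior, a short arc $c\subset hW^u$ joins that arc to a point off it. By (λ), two nearby arcs of $W^u$ bound a sub-box $Q'$ that strictly separates the endpoints of $c$.

Let $Q$ be a thin box along an arc of $W^u$ containing $h^{-1}c$. Then every horizontal crossing of $hQ$ contains a vertical crossing of $Q'$. Apply Lemma 3.1 to the pairs $(E,Q)$ and $(E,Q')$. ∎

The heart of the proof is the following statement.

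**Proposition 3.3.** *There is no infinite family of pairwise disjoint $G$-translates of $W^u$.*

Replacing $f$ by $f^{-1}$ gives the versions of Lemma 3.2 and Proposition 3.3 for $W^s$.

### 3.2. Proposition 3.3 implies Theorem D

We play ping-pong with paths, as in [FH] and [HX]. Suppose $W^u$ and $W^s$ both have infinite orbits. By Proposition 3.3 and Ramsey's theorem, there are pairwise crossing translates $h_1W^u,\dots,h_4W^u$, and a translate $hW^s$ that crosses $W^s$.

Lemma 3.2 gives a box $E$ such that, for $i\ne j$, each horizontal crossing of $h_iE$ contains a vertical crossing of $h_jE$. Let $b=f^nhf^{-n}$ with $n$ large. By the stable version of Lemma 3.2, both $b$ and $b^{-1}$ take each vertical crossing of $E$ to a path containing two disjoint horizontal crossings of $E$.

Put $x=h_2bh_1^{-1}$ and $y=h_4bh_3^{-1}$. Each of $x^{\pm1},y^{\pm1}$ has the form $h_kb^{\pm1}h_j^{-1}$. It takes a horizontal crossing of any $h_iE$ with $i\ne j$ to a path containing two disjoint horizontal crossings of $h_kE$.

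So the powers of a non-trivial cyclically reduced word take a suitable smooth path to paths of unbounded length. Hence $\langle x,y\rangle\cong F_2$, a contradiction. ∎

### 3.3. Proof of Proposition 3.3

Suppose the curves $h_jW^u$, $j\geq1$, are pairwise disjoint. In Steps 1–4 we rescale the $h_j$ by powers of $f$ and produce elements close to the identity on part of the horseshoe. In Steps 5–6 we show that these elements have non-zero flux.

Fix a box $R$ with $\mu(R)<1/2$.

**Step 1: overlap forces a crossing.** *There are $N\geq1$ and an arc $\sigma_1\subset W^s$ with the following property. Let $k\in G$ satisfy $kW^u\cap W^u=\emptyset$, $k\sigma_1\cap\sigma_1=\emptyset$ and $kR\cap R\ne\emptyset$. Then a horizontal side of $R$ crosses $kf^{-N}R$ horizontally, or a vertical side of $R$ crosses $kf^NR$ vertically.*

For each side $e$ of $R$, choose a box $B_e$ of area less than $\mu(R)$, divided into a $7\times7$ grid of boxes, with $e$ inside the central cell. Let $\sigma_1$ contain the vertical sides of $R$ and of all the cells.

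The discs $R$ and $kR$ meet and have the same area, less than $1/2$. So $\partial R$ meets $ke$ for some side $e$. Horizontal sides of $R$ miss the horizontal grid lines of $kB_e$, and vertical sides miss the vertical grid lines.

Suppose no horizontal side crosses a cell of $kB_e$ horizontally, and no vertical side crosses one vertically. Then a side that meets a non-peripheral cell stays in that cell and its neighbours. Going around $R$ gives $\partial R\subset kB_e$. The disc $kB_e$ then contains $R$ or its complement, which is impossible by area.

So one of these crossings occurs. By Lemma 3.1, choose $N$ such that $f^NR$ passes through every cell and every cell passes through $f^{-N}R$. This proves Step 1.

Put $R_-=f^{-N}R$ and $R_+=f^{N+1}R$.

**Step 2: a common scale.** *For every $m$ and every arc $\sigma\subset W^s$, there are $k_1,\dots,k_m\in G$ and embedded arcs $\alpha,\tau$ such that:*

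*(a) the curves $k_jW^u$ are disjoint from each other and from $\alpha$, and the arcs $k_j\sigma$ are disjoint from each other and from $\tau$;*

*(b) $\alpha\cap\tau$ is empty or a common endpoint;*

*(c) $\alpha$ crosses every $k_jR_-$ horizontally, and $\tau$ crosses every $k_jR_+$ vertically.*

We may assume $\sigma\supset\sigma_1$. Take a large finite set $J$ of indices. The points $h_jp$ are distinct, so for some $n_*$ the sets $\bigcup_{n\ge n_*}h_jf^n\sigma$, $j\in J$, are pairwise disjoint.

Let $r(n)$ be the largest size of a pairwise disjoint family of discs $h_jf^lR$ with $j\in J$ and $l\ge n$. It is non-increasing in $n$ and at most $1/\mu(R)$. Increase $n_*$ so that $r(n)$ is constant for $n\ge n_*$.

Choose a disjoint family of that size, and call its members the *references*. Take their exponents $l\geq n_*$ so large that their vertical sides are too short to cross any $h_jf^{n_*+N}R$, $j\in J$, vertically. Discard the indices used by the references.

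For each remaining $j$ and each $n\ge n_*$, the disc $h_jf^nR$ meets a reference, by maximality. By Step 1, at least one of the following holds:

- $H_n$: a horizontal side of a reference crosses $h_jf^{n-N}R$ horizontally;
- $V_n$: a vertical side of a reference crosses $h_jf^{n+N}R$ vertically.

Now $V_{n_*}$ fails, so $H_{n_*}$ holds. Also $H_n$ fails for large $n$, because by Lemma 3.1 the horizontal crossings of $h_jf^{n-N}R$ become arbitrarily long. Let $n_j$ be the last $n$ for which $H_n$ holds. Then $V_{n_j+1}$ holds. Put $k_j=h_jf^{n_j}$.

There are at most $4/\mu(R)^2$ choices for the two sides involved. If $J$ is large enough, $m$ indices share the same horizontal side $\alpha$ and vertical side $\tau$. Property (b) holds because the references are disjoint. This proves Step 2.

**Step 3: a box missed by $\alpha$ and $\tau$.** Choose arcs $I\subset W^u$ and $I'\subset W^s$ through $p$, with transverse homoclinic endpoints. By (λ), we can arrange that on each side of $p$ the arc $I$ runs through $R_+$ parallel to a horizontal side, and $I'$ runs through $R_-$ parallel to a vertical side.

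Take three disjoint thin boxes $E_1,E_2,E_3$ along $I$, and three disjoint thin boxes $E'_1,E'_2,E'_3$ along $I'$. Let $P_a$ be the component of $E_a\cap E_a'$ near $p$. If the boxes are close enough to $I$ and $I'$, then $P_a$ is a passage of $E_a$ through $E'_a$. Moreover, on each side of $P_a$, and disjoint from it, there is a passage of $E_a$ through $R_+$ and a passage of $R_-$ through $E'_a$. These boxes are fixed once and for all. By (c):

*(d) $\tau$ crosses $k_jE_a$ vertically on both sides of $k_jP_a$, and $\alpha$ crosses $k_jE'_a$ horizontally on both sides of $k_jP_a$.*

Let $\sigma$ contain the vertical sides of the $E'_a$, and suppose $\tau$ meets $k_jP_a$. By (a), $\tau$ misses the vertical sides of $k_jE_a'$. By (b), it cannot pass the two horizontal crossings in (d). So $\tau\subset k_jE'_a$, which happens for at most one $a$. Likewise $\alpha$ meets $k_jP_a$ for at most one $a$.

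Starting with $3m$ elements, we may therefore add to Step 2:

*(e) for one value of $a$, every $k_jP_a$ is disjoint from $\alpha\cup\tau$.*

**Step 4: elements close to the identity.** Fix a small $\delta>0$; we may assume that the long sides of the boxes in Step 3 are within $C^1$ distance less than $\delta$ of $I$ and $I'$.

A *horizontal line* is an arc of $W^u$ that crosses $E_a$ strictly between its horizontal sides, and is a graph over $I$ (slightly extended) of $C^1$ norm less than $\delta$. Define *vertical lines* in $E_a'$ similarly. Each line meets $P_a$ in one arc. A horizontal and a vertical line meet once in $P_a$, transversely. Let $Z_a\subset P_a$ be the countable set of these intersection points. By (λ), each line is a limit of lines from both sides.

*For some $a$ there is a sequence $g_n\in G$ such that:*

*(i) $g_nW^u\cap W^u=\emptyset$, and each arc of $W^s$ is disjoint from its $g_n$-image for large $n$;*

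*(ii) for each $z\in Z_a$ and each neighbourhood $O$ of $z$, there is a neighbourhood $O'$ of $z$ with $g_n^{\pm1}O'\subset O$ for all large $n$.*

Each $z\in Z_a$ lies inside the central cell $C$ of arbitrarily small $5\times5$ grids formed by lines in $P_a$. Let $C^+$ be the central $3\times3$ block. Fix finitely many such grids for each $a$, and an arc $\sigma$ containing all their vertical lines. Take $k_1,\dots,k_m$ and $a$ satisfying (a)–(e). We claim that for large $m$ there are $i\ne j$ with
$$k_jC\subset k_iC^+\quad\text{and}\quad k_iC\subset k_jC^+\tag{1}$$
for all the chosen grids in $P_a$. This suffices. Let $\sigma$ exhaust $W^s$, let the lists of grids exhaust a countable family with arbitrarily small grids at every point, and take $g_n=k_i^{-1}k_j$ along a subsequence on which $a$ is constant.

To prove the claim, list all cells of the chosen grids in $P_a$ as $C_1,\dots,C_s$. The sets $k_jC_1\times\dots\times k_jC_s\subset M^s$ all have the same measure $c>0$. So some tuple lies in at least $cm$ of them. We can choose it with distinct coordinates, none lying on any $k_jW^u$ or $k_jW^s$. Keep only those indices $j$, and let $X$ be the set of coordinates.

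Cut $M$ along $\tau$ and puncture it at $X$. The topological type of the resulting surface $\Sigma$ does not depend on $m$. For a horizontal grid line $\ell$, let $\ell_j$ be the closure of the component of $k_j\ell\setminus\tau$ that contains $k_j(\ell\cap P_a)$. By (d) and (e), it is a properly embedded arc in $\Sigma$. By (a), these arcs are disjoint for different $j$.

Each $\ell_j$ is essential, because it crosses exactly once a path in $k_jP_a$ joining the punctures of two adjacent cells. Disjoint essential arcs in $\Sigma$ fall into a bounded number of parallelism classes. The same applies to vertical lines, with $\alpha$ in place of $\tau$. So for large $m$ there are $i\ne j$ such that $\ell_i$ and $\ell_j$ are parallel for every grid line $\ell$.

Suppose $k_jC\not\subset k_iC^+$. Take a path $\eta$ in the interior of $k_jC$, starting at the puncture $x$ of $C$ and stopping at its first point $w$ on $\partial(k_iC^+)$. By symmetry, assume $w$ is on the top side. Let $\ell$ and $\ell'$ be the top lines of $C$ and $C^+$, and let $D\subset\Sigma$ be the unpunctured disc between $\ell_i$ and $\ell_j$.

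Consider the punctures of the two cells above $C$. A path joining them in $k_iP_a$ crosses $\ell'_i$ once and misses $\ell_i$. So $\ell'_i$ is essential and not parallel to $\ell_i$. It is disjoint from $\ell_i\cup\ell_j$, hence from $D$.

Thus neither $x$ nor $w$ lies in $D$. But $\eta$ misses $\tau$ and $\ell_j$, and its mod $2$ intersection number with $\ell_i$ is $1$. This contradiction proves (1), and with it Step 4.

Write $Z=Z_a$. Call an arc of $W^u$ or $W^s$ *admissible* if its endpoints lie in $Z$.

**Step 5: control along whole arcs.** *Property (ii) holds with any admissible arc $c$ in place of $z$.*

Say $c\subset W^u$; the other case is symmetric. Extend $c$ slightly at both ends to points $w,w'\in Z$. Take a thin box $S\subset O$ around $c$, with corners in $Z$ and vertical sides through $w$ and $w'$.

If $S$ is thin enough, (ii) shows that the images of its vertical sides under $g_n^{\pm1}$ stay a definite distance from $c$ for large $n$. So $g_n^{\pm1}c$ misses the vertical sides. It misses the horizontal sides by (i), and it meets $S$ by (ii). Hence $g_n^{\pm1}c\subset S$.

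Apply this conclusion to the horizontal sides of $S$, which are admissible. We find that $g_n^{\pm1}(\partial S)$ misses a fixed connected neighbourhood $O'$ of $c$ for large $n$. So $g_n^{\pm1}O'\subset S$, as required.

*Orient $c$. After passing to a subsequence, and reversing the orientation if necessary, the $g_n$ push $c$ to the left.* By this we mean that there are a strip $S$ around an extension of $c$, and a strip neighbourhood $O\subset S$ of $c$, such that for large $n$ the map $g_n$ takes the closed left half of $O$ into the open left half of $S$.

Indeed, extend $c$ to admissible arcs $c\subset c_1\subset c_2$, each in the interior of the next. Let $S_2$ be a thin strip with central arc $c_2$, and let $S$ be its part over $c_1$. Choose $O$ with $g_nO\subset S$ for large $n$. We have $g_n^{-1}c_1\subset S_2\setminus c_2$ for large $n$, so we may assume that $g_n^{-1}c_1$ lies in the right half.

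The closed left half of $O$ is then mapped to a connected subset of $S\setminus c_1$. That half contains a point $z\in Z$ off $c_1$, and $g_nz\to z$. So the image lies on the left.

**Step 6: flux.** Fix a vertical line. Its points in $Z$ are densely ordered along it, but their parameters on $W^u$ form a closed discrete set. So there are three of them whose middle point along the line is not their middle point along $W^u$.

Take admissible arcs of $W^u$ and of the line containing these three points. Pass to a subsequence and orient both arcs so that they are pushed to the left. Two of the points, $z$ and $z'$, occur in opposite orders on the two arcs. We obtain a loop $\gamma=u\cup v$, where $u\subset W^u$ runs from $z$ to $z'$, $v\subset W^s$ runs back, and both are pushed to the left.

The loop need not be simple, so we unfold it. Take thin strips around $u$ and $v$, and glue them only along the two small squares in which they meet at $z$ and $z'$. This gives an annulus $\mathcal A$ of area less than $1$, immersed in $M$, in which $\gamma$ is a simple core curve. By Step 5, for large $n$ the loop $g_n\gamma$ lifts to a loop in $\mathcal A$ homotopic to $\gamma$.

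By (ii), we can make the squares so small that their $g_n$-preimages lie close to $z$ and $z'$. There $u$ and $v$ meet only at their endpoints. So the lift of $g_n\gamma$ is simple.

It is also disjoint from $\gamma$. By (i), an intersection could only occur in one of the squares, say as $g_ny\in v$ with $y\in u$ near the corner.

- If $\gamma$ turns left there, then $y$ lies on the closed left side of $v$. So $g_ny$ lies strictly to the left of $v$.
- If $\gamma$ turns right there, then $v$ lies on the closed right side of $u$, while $g_ny$ lies strictly to the left of $u$.

Both cases are impossible, and the same holds with $u$ and $v$ exchanged.

The two loops therefore bound a sub-annulus of $\mathcal A$. It gives a $2$-chain with boundary $\pm(g_n\gamma-\gamma)$ and area strictly between $0$ and $1$. Since $g_n$ is Hamiltonian, every such chain has integer area. This contradiction proves Proposition 3.3. ∎

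### 3.4. The analytic case

**Corollary 3.4.** *If a group $G\subset\mathrm{Ham}^\omega(M)$ does not contain $F_2$ and has an element of positive entropy, then it has a metabelian subgroup of finite index.*

*Proof.* By Theorem D, after replacing $f$ by $f^{-1}$ if necessary, a finite index subgroup $G_0$ preserves $W^u$ and its orientation.

By [Ha], there are $C^1$ coordinates near $p$ in which $f(x,y)=(\lambda x,y/\lambda)$ with $\lambda>1$. Iteration extends them to a neighbourhood of any arc of $W^u=\{y=0\}$. The density of $\mu$ is continuous and $f$-invariant, so it is constant on $W^u$. Hence, if $g\in G_0$ acts on $W^u$ by $x\mapsto \psi(x)$, then
$$g(x,y)=\big(\psi(x)+o(1),\ y/\psi'(x)+o(y)\big).$$

Iterate an arc of $W^u$ transverse to $W^s$ at a point $(0,\kappa)$, $\kappa\neq 0$. This gives arcs $c_n\subset W^u$ that are graphs $y=\lambda^{-n}(\kappa+o(1))$ over any prescribed bounded interval. If $\psi'(x_1)>1>\psi'(x_2)$, the image of the part of $c_n$ between $x_1$ and $x_2$ passes from one side of $c_n$ to the other. Two arcs of an injectively immersed line cannot do this. So $\psi(x)-x$ is monotone.

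If $g$ fixes two points of $W^u$, it therefore fixes an interval, and by analyticity all of $W^u$. By (λ), fixed points then accumulate on every small analytic arc transverse to $W^u$. So $g$ fixes an open set, and $g=1$.

Thus $G_0$ acts faithfully on $\mathbb R$, and each non-trivial element fixes at most one point. By Solodov's theorem such a group is metabelian [FF]. ∎

## 4. Twisting elements

Say that $f$ *twists* if $\bar f$ has an invariant open annulus $A\subset\bar M$, on which it is isotopic to the identity, with the following property. There is an uncountable family $\mathcal C$ of disjoint invariant continua, each separating the ends of $A$. For a fixed lift, all points of each $C\in\mathcal C$ have the same rotation number, and different members have different rotation numbers.

The next argument follows [FH, §§6–7], adapted to arbitrary genus.

**Proposition 4.1.** *If a group $G\subset\mathrm{Ham}^\omega(M)$ contains a twisting element $f$ and does not contain $F_2$, then it is virtually abelian.*

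*Proof.* If the core of $A$ separates $\bar M$, put $\hat M=\bar M$. Otherwise let $\hat M$ be the infinite cyclic cover dual to the core. In that case identify $A$ with one of its lifts, lift $f$ so that it preserves $A$, and lift each $h\in G$ by its Hamiltonian isotopy. The deck group commutes with these lifts, so a non-abelian free group of lifts projects injectively.

For $C\in\mathcal C$, let $D^\pm(C)$ be the components of $\hat M\setminus C$ containing the two ends of $A$.

**Step 1.** *Let $C$ lie below $C'$, and put $D^-=D^-(C)$ and $D^+=D^+(C')$. For every $h\in G$, one of the four sets $D^\pm\cap hD^\pm$ is empty.*

Suppose not. Let $K=\hat M\setminus(D^-\cup D^+)$, and let $A_0\subset A$ be an essential closed annulus containing $K$ in its interior. Each $hD^\pm$ is connected and meets both $D^-$ and $D^+$. So there are paths $\beta_\pm$ in $A_0$, joining its boundary circles, with $\beta_\pm\cap K\subset hD^\pm$. Likewise there are paths $\beta'_\pm$ across $hA_0$ with $\beta'_\pm\cap hK\subset D^\pm$.

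Let $\mathcal X$ be the set of paths in $K$ that join $C$ and $C'$ and miss $\beta_-$. It contains a subpath of $\beta_+$. Define $\mathcal X'$ similarly, using $hK$ and $\beta'_-$.

Members of $\mathcal X$ miss $\beta_-$, so their lifts to the universal cover of $A_0$ have uniformly bounded diameter. The rotation numbers on $C$ and $C'$ differ. They are attained uniformly in both time directions, since all invariant measures on each continuum have the same mean displacement.

So for all large $|n|$ and all $c\in\mathcal X$, the path $f^nc\subset K$ meets $\beta_-$ and $\beta_+$ alternately many times. It then contains two subpaths in $hK$ joining $hC$ and $hC'$, with disjoint parameter intervals. They lie in $K$, so they miss $\beta_-'$ and belong to $\mathcal X'$.

The symmetric statement holds for $hf^nh^{-1}$. A fixed path contains only a bounded number of such subpaths. So for large $n$, no alternating product of non-zero powers of $f^n$ and $hf^nh^{-1}$ is trivial, and they generate $F_2$. This contradiction proves Step 1.

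**Step 2.** *A finite index subgroup $G_0$ preserves $D^\pm(C)$ up to null sets, for infinitely many $C$.*

The sets $\hat M\setminus(D^-(C)\cup D^+(C))$ are pairwise disjoint, and $C\mapsto\mu(A\cap D^-(C))$ is injective. After discarding countably many members, we may assume that these sets are null, and that each $C$ bounds regions of arbitrarily small area with other members. Step 1 then shows that, for every $C$ and $h$, one of the four open sets $D^\pm(C)\cap hD^\pm(C)$ is empty.

In the cyclic cover, the two intersections with equal signs contain neighbourhoods of the ends. The other two have equal area, because $h$ has zero flux. So both are empty, and we take $G_0=G$.

In the separating case, we may assume $\mu(D^-(C))<1/2$ for uncountably many $C$. For these $C$, the translates of $D^-(C)$ are equal or disjoint up to null sets. Choose one such $C_0$ with infinitely many others above it. The stabilizer $G_0$ of $D^-(C_0)$, up to null sets, has finite index and preserves those larger sets $D^-(C)$.

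**Step 3.** *$G_0$ is abelian.*

For $C$ below $C'$ as in Step 2, the interior of the closure of $D^+(C)\cap D^-(C')$ is a $G_0$-invariant open annulus, and $G_0$ preserves its ends. So $A$ contains infinitely many disjoint essential annuli $V$ of this kind.

Let $k\ne1$ be a commutator in $G_0$. It has zero mean rotation number on the prime end compactification of each $V$, so it has a fixed point in $V$ [FH, Lemma 4.2].

On the sphere obtained by adding the two ends to $V$, the fixed set of $k$ is disconnected. Otherwise a complementary component would be a disc, invariant by [BK], and Brouwer's plane translation theorem would give a fixed point in it. Hence either $V$ contains a whole component of $\mathrm{Fix}(\bar k)$, or $V$ contains an essential simple closed curve free of fixed points.

One of these alternatives holds for infinitely many $V$. Since every $V$ contains a fixed point, in either case $\mathrm{Fix}(\bar k)$ has infinitely many components. This contradicts (An). ∎

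## 5. Zero entropy

**Proposition 5.1.** *Let $f\in\mathrm{Ham}^\omega(M)$ be non-trivial with zero entropy. Suppose that $M$ has positive genus, or that $\bar f$ has infinite order and at least three periodic points. Then some iterate of $f$ twists.*

We use the following results. Write $x\to y$ if every neighbourhood of $x$ has a forward iterate meeting any given neighbourhood of $y$. A *Birkhoff cycle* is a finite cycle of such connections.

**(LT1)** For a zero entropy homeomorphism of the open annulus isotopic to the identity, the rotation number exists and is continuous on the set of non-wandering points with relatively compact orbit. Periodic points forming a Birkhoff cycle have equal rotation numbers [LT, Theorem A and Corollary C].

**(LT2)** For a zero entropy orientation-preserving homeomorphism of $S^2$, each non-fixed periodic point lies in an invariant open annulus without fixed points. On this annulus the map is isotopic to the identity, and some lift has all its rotation numbers in $[0,1]$ [LT, Theorem G].

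**(LC1)** An identity isotopy is homotopic to a maximal isotopy $\mathcal I$ that fixes at least the same points [BCL]. The closed trajectory of a non-fixed periodic point is homotopic, in the complement of $\mathrm{Fix}(\mathcal I)$, to a loop positively transverse to an oriented foliation with singular set $\mathrm{Fix}(\mathcal I)$. For a Hamiltonian isotopy, $\mathrm{Fix}(\mathcal I)\neq\emptyset$ [LC1]. On the sphere, the regions where the winding number of a transverse loop is largest and smallest contain singular points, by Poincaré–Bendixson.

**(LC2)** A non-trivial Hamiltonian homeomorphism of a closed surface of positive genus has periodic points of arbitrarily large period. So does a non-trivial orientation- and area-preserving homeomorphism of $S^2$ with at least three fixed points [LC2].

By the variational principle, zero entropy passes to the end compactifications of the invariant domains and covering spaces used below. Indeed, away from the ends they map to $\bar M$ with countable fibres.

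**Lemma 5.2.** *Let $F$ be an orientation- and area-preserving homeomorphism of $S^2$ with zero entropy, infinite order and at least three periodic points. Then some iterate of $F$ twists.*

*Proof.* Pass to an iterate with three fixed points, and take a maximal isotopy fixing them. By (LC2) there is a non-fixed periodic point. By (LC1) it has non-zero rotation number in $A=S^2\setminus\{w_1,w_2\}$, for some singular points $w_1,w_2$. A third singular point has rotation number $0$.

By (PB), after passing to a further iterate, there are four periodic points whose rotation numbers lie in the interiors of four disjoint intervals $[n_i,n_i+1]$, with $n_i\in\mathbb Z$. Let $B_i$ be the annuli given by (LT2) around them.

Each $B_i$ is essential in $A$, since otherwise its periodic points would have integer rotation number. So recurrent points of $B_i$ have rotation number in $[n_i,n_i+1]$, and the $B_i$ are disjoint.

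The two middle annuli, together with the region between them, form a relatively compact invariant open set. By (LT1), the rotation number is continuous there. For each $t$ strictly between the two corresponding intervals, the level set of $t$ separates these two annuli. So it has a component $C_t$ that separates them. The continuum $F(C_t)$ is also such a component, and it meets $C_t$ because area is preserved. Hence $F(C_t)=C_t$. ∎

*Proof of Proposition 5.1.* Lemma 5.2 covers genus $0$, so assume the genus is positive. By (LC2), $f$ has periodic points of arbitrarily large period. Pass to an iterate that fixes all its periodic points on $\partial M$.

**Step 1.** *For some $q$, there is $z\in\mathrm{Fix}(f^q)\setminus\mathrm{Fix}(f)$ that is non-isolated in $\mathrm{Fix}(f^q)$ or has index different from $1$.*

Otherwise, by (An) and the Lefschetz formula,
$$\#\big(\mathrm{Fix}(f^q)\setminus\mathrm{Fix}(f)\big)=\chi(M)-\sum_K\mathrm{ind}(f^q,K),$$
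where $K$ runs over the finitely many components of $\mathrm{Fix}(f)$.

If $K$ is a single interior point, its index is bounded in $q$ [SS]. Otherwise each point of $K$ is non-isolated or on the boundary, so $Df$ has positive eigenvalues there. Near such a point, in a chart,
$$f^q(x)-x=\Big(\sum_{i<q}Df^i+o(1)\Big)(f(x)-x),$$
and $\sum_{i<q}Df^i$ has positive eigenvalues. In a metric with geodesic boundary, the geodesic homotopy from $f$ to $f^q$ therefore creates no new fixed points near $K$. So $\mathrm{ind}(f^q,K)=\mathrm{ind}(f,K)$.

Thus the number of non-fixed periodic points is bounded, a contradiction.

**Step 2.** *The point $z$ lies in a periodic open disc or annulus of $\bar M$.*

Take a maximal Hamiltonian isotopy of $\bar f$. If the closed trajectory of $z$ is contractible, let $\hat M$ be the universal cover of $\bar M$. Otherwise let $\hat M$ be the annular cover given by the maximal cyclic subgroup containing its class. Lift the isotopy, let $\hat f$ be its endpoint, and let $\hat z$ be a lift of $z$ with the same period. Compactify $\hat M$ to a sphere by adding its ends.

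There are singular points $w_1,w_2\in\hat M$ such that $\hat z$ has non-zero rotation number in the sphere minus $\{w_1,w_2\}$. In the plane, choose $w_1$ by (LC1) and $w_2$ far away. In the annulus, choose them near the two ends. The ends themselves have rotation number $0$. By (LT1), no Birkhoff cycle of periodic points contains both $\hat z$ and an end.

We claim that some neighbourhood of $\hat z$ has bounded orbit. By area preservation, an open set with bounded forward or backward orbit has bounded orbit. So if the claim fails, then $e'\to\hat z\to e$ for some ends $e,e'$. By the previous paragraph, $e\ne e'$, $e\not\to e'$ and $e\not\to\hat z$.

Hence the forward orbit $O$ of some neighbourhood of $e$ misses neighbourhoods of $e'$ and of $\hat z$. Since $\hat fO\subset O$ and the flux is zero, $\hat fO$ is dense in $O$. So $\overline O$ is a closed invariant neighbourhood of $e$ that misses $\hat z$. This contradicts $\hat z\to e$ and proves the claim.

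Next, the orbit of a small enough neighbourhood of $\hat z$ projects injectively to $\bar M$. Otherwise, by boundedness, another lift $\hat z'$ of $z$ lies in the closure of the orbit of every neighbourhood of $\hat z$. Then $\hat z'$ has bounded orbit, so it is periodic. By Poincaré recurrence, $\hat z\to\hat z'\to\hat z$. There are two cases.

- If $\hat M$ is an annulus and the genus is at least $2$, periodicity of $\hat z'$ contradicts the malnormality of maximal cyclic subgroups.
- Otherwise the cover is regular, and $\hat z'=T\hat z$ for a deck transformation $T$ of infinite order. Then $\hat z,T\hat z,\dots,T^n\hat z$ lie in a Birkhoff cycle. For large $n$, the point $T^n\hat z$ has rotation number $0$, contradicting (LT1).

So $z$ has a periodic connected open neighbourhood whose fundamental group has cyclic image in $\pi_1(\bar M)$. Adding the discs bounded by its contractible simple loops gives a periodic open disc or annulus (see [KT] for this filling).

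**Step 3.** Compactify this domain to a sphere by adding its ends. The return map has zero entropy, and it has infinite order by (An).

It also has at least three periodic points. For an annulus, take $z$ and the two ends. For a disc, if $z$ and the end were the only fixed points of $f^q$, both would have index $1$ by (Ind), contrary to Step 1. Now apply Lemma 5.2. ∎

## 6. Proof of Theorem A

First let $G\subset\mathrm{Ham}^\omega(M)$ be a group not containing $F_2$. By Proposition 4.1, we may assume that no element twists.

**Case 1: some element has positive entropy.** By Corollary 3.4, $G$ has a metabelian subgroup $G_0$ of finite index. In genus $0$, solvable subgroups are virtually abelian [FH, Proposition 1.10].

In positive genus, suppose $G_0$ is not abelian. By Proposition 5.1, the non-trivial elements of the abelian normal subgroup $[G_0,G_0]$ have positive entropy. A subgroup of $\mathrm{Diff}^\omega_\mu(M)$ with an abelian normal subgroup containing an element of positive entropy is virtually cyclic [FH, Proposition 3.3].

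**Case 2: all elements have zero entropy.** Assume $G$ is non-trivial. By Proposition 5.1, the genus is $0$, and each $\bar g$ has finite order or at most two periodic points. So each $\bar g\ne1$ has at most two fixed points, and $M$ is a sphere, a disc or an annulus.

On the sphere, $G$ embeds in $SO(3)$ by Theorem B. It is virtually solvable by Tits' theorem [Ti]. Its closure is then a compact virtually solvable Lie group, so it is virtually abelian.

On the disc or annulus, suppose $g\ne1$ fixes a boundary point. Then $g$ has infinite order. In the case of the disc, blow up an interior fixed point. We obtain an area-preserving homeomorphism of the closed annulus with a periodic point. Such a map has infinitely many interior periodic points [Fr2], a contradiction. So $G$ acts freely on a boundary circle, and it is abelian by Hölder's theorem.

This proves the second assertion of Theorem A.

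Now let $G\subset\mathrm{Diff}^\omega_\mu(M)$ be any group not containing $F_2$, and let $G_1$ be its subgroup of isotopically trivial elements. By the Tits alternative for mapping class groups [Iv, Mc], $G/G_1$ is virtually abelian.

The mean rotation vector is a homomorphism from $G_1$ to an abelian group, so $[G_1,G_1]\subset\mathrm{Ham}^\omega(M)$. By the first part, $[G_1,G_1]$ is virtually abelian. Virtually solvable groups are closed under extensions, so $G$ is virtually solvable. ∎
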